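\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Maslov zero tori in Calabi--Yau threefolds]{Homology classes of Maslov zero tori in Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a simply connected projective Calabi--Yau threefold in which every non-zero class in the third integral homology is represented by an embedded Lagrangian torus of Maslov class zero. In symplectic tori and K3 surfaces such classes are always primitive. We also find non-primitive tori in hyperk\"ahler manifolds, and a null-homologous Maslov zero torus in a simply connected symplectic six-manifold with $c_1=0$.
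\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lagrangian tori of Maslov class zero are scarce. There are none in $\bC^n$, by a theorem of Viterbo \cite{Viterbo}, and in a closed Calabi--Yau manifold the examples one expects to meet are the fibres of Strominger--Yau--Zaslow fibrations \cite{SYZ}. The fibre of a fibration with a section has primitive homology class. A question usually attributed to Seidel (see \cite{SS,EV}) asks whether the Maslov condition alone is responsible for this: \emph{must an embedded Maslov zero Lagrangian torus in a Calabi--Yau manifold represent a non-zero primitive class?}

The answer is positive for the standard torus $T^{2n}$, by Abouzaid and Smith \cite{AS}. Sheridan and Smith \cite{SS} used homological mirror symmetry to give a positive answer for certain symplectic K3 surfaces, and Entov and Verbitsky \cite{EV} extended both results to all symplectic forms of K\"ahler type on tori and K3 surfaces. The next case is that of threefolds. We show that there the answer is negative, and that in fact no non-zero class can be excluded.

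Let $S\subset\bP^3$ be a smooth cubic surface, and let
\[
X\ \subset\ Y=\bP^1\times\bP^1\times S
\]
be a smooth anticanonical divisor, that is, a divisor of multidegree $(2,2,1)$. This is a simply connected projective threefold with trivial canonical bundle, and $H_3(X;\bZ)\cong\bZ^{68}$. Equip it with any K\"ahler form $\omega$ whose class is the restriction of an ample class on $Y$.

\begin{thm}\label{thm:main}
Every non-zero class in $H_3(X;\bZ)$ is represented by an embedded oriented Lagrangian torus in $(X,\omega)$ of Maslov class zero.
\end{thm}

The divisibility of a homology class is a diffeomorphism invariant, so we obtain:

\begin{cor}
The threefold $X$ contains infinitely many Maslov zero Lagrangian tori, no two of which are related by a diffeomorphism of $X$. For each $k\geq2$, one of them is null-homologous with coefficients in $\bZ/k$.
\end{cor}

The proof has two independent halves. First, $X$ contains a real hypersurface $S^1\times F$, with $F$ a K3 surface, along which the symplectic form is pulled back from $F$. A Lagrangian torus in $F$ therefore sweeps out one in $X$. The class of the former is primitive, but the class of the latter only remembers it modulo the lattice $N$ of classes which extend over $X$. An isotropic vector can be primitive and yet arbitrarily divisible modulo $N$, and this gives a torus of each positive divisibility. Second, we prove that symplectomorphisms of $X$ realise the whole of $\Sp(68,\bZ)$. The decisive point here is a degeneration with three nodes whose vanishing cycles sum to zero.

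\begin{rem}
The hypersurface $S^1\times F$ is the neck familiar from Tyurin degenerations and from the doubling construction \cite{Tyurin,DY}. Building Lagrangians by parallel transport in a fibration is also standard, see for instance \cite{ST}. Our monodromy computation follows the approach of Beauville \cite{Beauville} for complete intersections, which rests on work of Janssen \cite{Janssen}.
\end{rem}

We do not decide whether the zero class is represented in $X$, or in any other simply connected projective Calabi--Yau threefold; the Appendix explains what stops the construction. The obstacle disappears if we give up the complex structure.

\begin{thm}\label{thm:zero}
There is a closed simply connected symplectic six-manifold with $c_1=0$ which contains an embedded Maslov zero Lagrangian torus that is null-homologous over $\bZ$.
\end{thm}

Without simple connectivity this would be unremarkable, since the Kodaira--Thurston manifold is fibred by such tori. Finally, primitivity is not restored by imposing the special Lagrangian condition, and it does not pass from K3 surfaces to their higher-dimensional analogues.

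\begin{thm}\label{thm:special}
There is a projective threefold with trivial canonical bundle and $b_1=0$, carrying a Ricci-flat K\"ahler metric, which contains for every $k\geq 1$ an embedded special Lagrangian torus whose class is non-zero and divisible by $k$.
\end{thm}

\begin{thm}\label{thm:hk}
For each $m\geq2$ there is a K3 surface $K$, and a K\"ahler form on the Hilbert scheme $K^{[m]}$, with the following property. For infinitely many primes $k$, there is an embedded Maslov zero Lagrangian torus in $K^{[m]}$ whose class is non-zero and divisible by $k$.
\end{thm}

\begin{rem}
A trivialisation $\Omega$ of the canonical bundle gives an oriented Lagrangian $L$ a \emph{phase map} $L\to S^1$, the argument of $\Omega$ on oriented frames. The Maslov class vanishes exactly when this map is null-homotopic. On a simply connected manifold $\Omega$ is unique up to homotopy, so the condition is preserved by symplectomorphisms. No Floer theory is used in this paper, and we make no claim that the tori of Theorem \ref{thm:main} are unobstructed. Homology has integer coefficients unless stated otherwise.
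\end{rem}

\section{Vanishing lattices}

Let $H$ be a free abelian group of finite rank with a unimodular skew-symmetric form. For $\Delta\subset H$, let $\Gamma_\Delta\subset\Sp(H)$ be the group generated by the transvections $x\mapsto x+(x\cdot\delta)\delta$ with $\delta\in\Delta$. The pair $(H,\Delta)$ is a \emph{vanishing lattice} if $\Delta$ generates $H$, is a single $\Gamma_\Delta$-orbit, and contains two elements with product $1$. We need the unimodular case of \cite[Theorem 2.5]{Janssen}.

\begin{thm}[Janssen]\label{thm:janssen}
If $(H,\Delta)$ is a vanishing lattice, then $\Gamma_\Delta$ contains the kernel of $\Sp(H)\to\Sp(H/2H)$.
\end{thm}

The next criterion could be extracted from Janssen's classification modulo $2$, but a direct argument is short.

\begin{prop}\label{prop:criterion}
Let $(H,\Delta)$ be a vanishing lattice. Suppose that $\Delta$ contains pairwise orthogonal elements $\delta_1,\delta_2,\delta_3$ whose sum lies in $2H$. Then $\Gamma_\Delta=\Sp(H)$.
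\end{prop}

\begin{proof}
Let $D$ be the image of $\Delta$ in $W=H/2H$. It is a single orbit, spans $W$, does not contain $0$, and satisfies
\begin{equation}\label{eq:closure}
a,b\in D,\quad a\cdot b=1\quad\Longrightarrow\quad a+b\in D.
\end{equation}
Transvections generate $\Sp(W)$, so by Theorem \ref{thm:janssen} it is enough to prove that $D=W\setminus\{0\}$. Call a subspace \emph{full} if its non-zero vectors lie in $D$.

Suppose $Q$ is full and $r\neq0$ lies in the radical of $Q$. Choose $d\in D$ with $d\cdot r=1$. We claim that $Q\oplus\langle d\rangle$ is full. Let $q\in Q$. If $d\cdot q=1$, then $d+q\in D$ by \eqref{eq:closure}. If $d\cdot q=0$, then $d+r$ and $q+r$ are elements of $D$ with product $1$, and again their sum $d+q$ lies in $D$.

The images of the $\delta_i$ are the non-zero vectors of a full isotropic plane. One application of the claim gives a full three-dimensional subspace with one-dimensional radical. A second gives a full non-degenerate subspace $Q$ of dimension four. Thus $W=Q\oplus Q^\perp$, and the image of $\Gamma_\Delta$ contains $\Sp(Q)$. Set
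\[
P=\{p\in Q^\perp\ |\ q+p\in D\text{ for some, equivalently every, }q\in Q\setminus\{0\}\}.
\]
Given $p,p'\in P$, choose distinct non-zero $q,q'\in Q$ with $q\cdot q'=1+p\cdot p'$. Applying \eqref{eq:closure} to $q+p$ and $q'+p'$ shows that $p+p'\in P$. Hence $P$ is a subspace.

Each $d\in D$ either lies in $Q\oplus P$ or is orthogonal to it. This is clear unless $d\in Q^\perp$ and $d\cdot p=1$ for some $p\in P$. In that case $q+p+d\in D$ for $q\neq 0$, so $p+d$, and therefore $d$, lies in $P$. It follows that $Q\oplus P$ is $\Gamma_\Delta$-invariant. It meets the orbit $D$, so it contains $D$, and $P=Q^\perp$.

We now know that $D$ contains every vector outside $Q^\perp$. If $p\in Q^\perp$ is non-zero, choose $p'\in Q^\perp$ with $p\cdot p'=1$ and $q\in Q\setminus\{0\}$, and apply \eqref{eq:closure} to $q+p'$ and $q+p'+p$.
\end{proof}

Vanishing lattices arise from the following classical facts, for which see \cite{Lamotke} or \cite[Chapters 2--3]{Voisin}.

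\begin{thm}[Lefschetz]\label{thm:lefschetz}
Let $M$ be a smooth $d$-dimensional member of a very ample linear system on a smooth projective variety $B$. The vanishing cycles of a Lefschetz pencil generate the kernel of $H_d(M)\to H_d(B)$. Their Picard--Lefschetz transformations generate the monodromy group of the family of all smooth members, and under this group they are all conjugate up to sign.
\end{thm}

\section{Lagrangian surfaces in K3 surfaces}

Let $F$ be a K3 surface. We identify $H_2(F)$ with $\Lambda=H^2(F)$, the even unimodular lattice of signature $(3,19)$. Let $\omega_F$ be a K\"ahler form whose class is a positive multiple of a primitive vector $h\in\Lambda$. The first lemma is a well-known application of hyperk\"ahler rotation \cite{HL}; we include the proof because Section \ref{sec:special} needs a variant of it.

\begin{lem}\label{lem:rotation}
Let $v\in\Lambda$ be primitive and orthogonal to $h$. If $v^2=0$, then $v$ is represented by an embedded Maslov zero Lagrangian torus in $(F,\omega_F)$. If $v^2=-2$, it is represented by a Lagrangian sphere.
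\end{lem}

\begin{proof}
By the local Torelli theorem, the small deformations of $F$ on which $h$ remains a K\"ahler class are parametrised by an open set of oriented positive planes $\Pi=\langle\re\Omega,\im\Omega\rangle$ in $h^\perp_\bR$. By Moser's argument we may replace $(F,\omega_F)$ by any one of them, with its Ricci-flat K\"ahler form in the class $[\omega_F]$.

Take $\Pi$ not orthogonal to $v$, and scale the holomorphic two-form so that
\[
\im\Omega\cdot v=0,\qquad \re\Omega\cdot v>0,\qquad (\re\Omega)^2=\omega_F^2 .
\]
As $\Pi$ varies, the line $\Pi\cap v^\perp$ spanned by $\im\Omega$ ranges over an open set of lines in $h_\bR^\perp\cap v^\perp$. For very general $\Pi$, the only integral classes orthogonal to both $h$ and $\im\Omega$ are therefore the multiples of $v$.

The hyperk\"ahler metric has a complex structure with K\"ahler form $\re\Omega$ and holomorphic two-form $\im\Omega+i\omega_F$. Its Picard group is $\bZ v$, so the class of any curve is a positive multiple of $v$, and every divisor of class $v$ is reduced and irreducible. By Riemann--Roch the line bundle $v$ has at least $2+v^2/2$ independent sections. If $v^2=-2$ we obtain a smooth rational curve. If $v^2=0$, distinct members of the linear system are disjoint, so it has no base points and its general member is a smooth curve of genus one. Both $\omega_F$ and $\im\Omega$ vanish on these curves, so they are Lagrangian with constant phase.
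\end{proof}

Write $U$ for the hyperbolic plane, with basis $e,f$ satisfying $e^2=f^2=0$ and $e\cdot f=1$.

\begin{lem}\label{lem:lattice}
Let $N\subset\Lambda$ be a primitive sublattice of signature $(1,r-1)$ containing $h$, where $r\geq6$, and suppose that $N^\perp\supset U$. For every $k\geq1$ there are $n\in N\cap h^\perp$ and an even integer $c>0$ such that
\[
v=n+k(e+cf)
\]
is primitive, isotropic and orthogonal to $h$.
\end{lem}

\begin{proof}
The lattice $N\cap h^\perp$ is negative definite of rank at least five, so it has a primitive isotropic vector over $\bZ_p$ for every prime $p$. By the Chinese remainder theorem it contains a vector $n$, divisible by no prime factor of $2k$, with $n^2\equiv0 \bmod 4k^2$. Dividing by an integer prime to $2k$, we may assume that $n$ is primitive. Write $n^2=-2k^2c$. Then $c$ is even and positive, and $v^2=v\cdot h=0$. A prime dividing $v$ would divide $v\cdot f=k$, and hence also $n$.
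\end{proof}

To find copies of $U$ we use \cite[Corollary 1.13.5]{Nikulin}.

\begin{thm}[Nikulin]\label{thm:nikulin}
An even indefinite non-degenerate lattice has $U$ as an orthogonal summand if its rank is at least $3+\ell$, where $\ell$ is the minimal number of generators of its discriminant group.
\end{thm}

\section{Tori of prescribed divisibility}

\subsection{The neck}
Put $V=\bP^1\times S$, so that $Y=\bP^1\times V$. Both $-K_V$ and $-K_Y$ are very ample. Cohomologous K\"ahler forms are symplectomorphic, so we may assume that $\omega$ is the restriction of a product form $\omega_Y=\omega_{\bP^1}+\omega_V$ with $[\omega_V]$ integral. Parallel transport for $\omega_Y$ identifies all smooth anticanonical divisors symplectically, and we are free to choose a convenient one.

Take a Lefschetz pencil of K3 surfaces $F_u=\{s_0+us_1=0\}$ in $|-K_V|$, with total space $\widetilde V\to\bP^1$. Choose the coordinate $u$ so that $F_u$ is smooth for $|u|<3$. Let $X$ be the pull-back of $\widetilde V$ under $u=z+z^{-1}$, namely
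\[
X=\{(z,x)\in\bP^1\times V\ |\ z\,s_0(x)+(z^2+1)\,s_1(x)=0\}.
\]
This is an anticanonical divisor, and it is smooth because the branch values $u=\pm2$ are regular values of the pencil.

By the hyperplane theorem $X$ is simply connected and $H_2(X)\cong\bZ^9$. Consequently $H_3(X)$ is torsion-free, with unimodular intersection form. We have $\chi(V)=18$, and the base curve of the pencil has Euler characteristic $K_V^3=-18$. Thus $\chi(\widetilde V)=0$ and $\chi(X)=-48$, which gives $b_3(X)=68$.

The hypersurface $\Sigma=X\cap\{|z|=1\}$ divides $X$ into halves $X_\pm$. Each of the discs $|z|<1$ and $|z|>1$ maps isomorphically onto $\bP^1\setminus[-2,2]$. Each half is therefore a Lefschetz fibration over a disc which contains every singular member of the pencil exactly once.

Write $F=F_0$ and $\omega_F=\omega_V|_F$. Parallel transport along the real axis gives diffeomorphisms $\psi_u\colon F\to F_u$, for $u\in[-2,2]$, such that $(u,x)\mapsto\psi_u(x)$ pulls $\omega_V$ back to $\omega_F$. Since $\omega_{\bP^1}$ vanishes on the unit circle, the diffeomorphism
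\begin{equation}\label{eq:neck}
S^1\times F\longrightarrow\Sigma,\qquad(\theta,x)\longmapsto\big(e^{i\theta},\psi_{2\cos\theta}(x)\big)
\end{equation}
pulls $\omega$ back to $\omega_F$. From now on we identify $\Sigma$ with $S^1\times F$ in this way.

\begin{lem}\label{lem:maslov}
If $L'\subset F$ is a Lagrangian torus of Maslov class zero, so is $S^1\times L'\subset X$.
\end{lem}

\begin{proof}
It is embedded and Lagrangian by \eqref{eq:neck}. The reciprocal of $s_0+us_1$ is a meromorphic three-form on $V$, whose residue is a holomorphic volume form $\Omega_u$ on $F_u$. The volume form $\Omega$ of $X$ is the residue of
\[
\frac{dz}{z\,s_0+(z^2+1)s_1}=\frac{dz}{z}\wedge\frac1{s_0+us_1}.
\]
Hence, up to an overall sign, along $\Sigma$ we have
\begin{equation}\label{eq:volume}
(\iota_{\partial_\theta}\Omega)|_{\{\theta\}\times F}=i\,\psi_u^*\Omega_u,\qquad u=2\cos\theta .
\end{equation}
The phase map of $S^1\times L'$ therefore factors through $[-2,2]\times L'$. On the deformation retract $\{0\}\times L'$ it is a constant multiple of the phase map of $L'$, so it is null-homotopic.
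\end{proof}

\subsection{Homology classes}
Let $N\subset\Lambda$ be the image of $H^2(V)$, and put $T=N^\perp$. By the hyperplane theorem and the Hodge index theorem, $N$ is primitive of signature $(1,7)$. It contains the primitive vector $h$ on the ray of $[\omega_F]$. The lattice $T$ is the kernel of $H_2(F)\to H_2(V)$. It has signature $(2,12)$, and its discriminant group, being isomorphic to that of $N$, has at most $8$ generators. Two applications of Theorem \ref{thm:nikulin} give
\begin{equation}\label{eq:UU}
T\supset U\oplus U=\langle e,f\rangle\oplus\langle e',f'\rangle .
\end{equation}
Define $\sigma\colon\Lambda\to H_3(X)$ by $\sigma(w)=[S^1\times w]$.

\begin{lem}\label{lem:kernel}
For $n\in N$, the class $S^1\times n$ vanishes in both $H_3(X_+)$ and $H_3(X_-)$. In particular $\sigma(N)=0$.
\end{lem}

\begin{proof}
Extend $n$ to $V$ and pull back to a class $\tilde n\in H^2(X_\pm)$. As $H^2(\Sigma)=H^2(F)$, we have $S^1\times n=\tilde n\cap[\Sigma]$. But $\Sigma$ is the boundary of $X_\pm$.
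\end{proof}

\begin{lem}\label{lem:dual}
For $t\in T$ there is a class $Z_t\in H_3(X)$ with $Z_t\cdot\sigma(w)=t\cdot w$ for all $w\in\Lambda$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:lefschetz}, $t$ is an integral combination of vanishing cycles of either of the fibrations $X_\pm$. A surface representing $t$ in the fibre $F$ over $z=i$ therefore bounds a three-chain in each half. We may take these chains to be products in a collar of $\Sigma$. Together they form a cycle which crosses $\Sigma$ transversely in $\{pt\}\times t$, and with a suitable orientation this is $Z_t$.
\end{proof}

\begin{prop}\label{prop:divisible}
For every $k\geq1$ there is an embedded Maslov zero Lagrangian torus $L_k\subset X$ whose class is $k$ times a primitive class.
\end{prop}

\begin{proof}
Take $v=n+k(e+cf)$ from Lemma \ref{lem:lattice} and represent it by a torus $L'$ using Lemma \ref{lem:rotation}. By Lemma \ref{lem:maslov}, $L_k=S^1\times L'$ has Maslov class zero. By Lemma \ref{lem:kernel} its class is $k\,\sigma(e+cf)$, and by Lemma \ref{lem:dual} we have $Z_f\cdot\sigma(e+cf)=1$.
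\end{proof}

\section{Monodromy}

\subsection{Basics}
Let $H=H_3(X)$, and let $\Gamma\subset\Sp(H)$ be the monodromy group of the family of smooth members of $|-K_Y|$. Parallel transport for $\omega_Y$ realises each element of $\Gamma$ by a symplectomorphism of $X$. Let $\Delta\subset H$ be the set of all vanishing cycles, with both orientations. Since $H_3(Y)=0$, Theorem \ref{thm:lefschetz} says that $\Delta$ generates $H$, that $\Gamma=\Gamma_\Delta$, and that $\Gamma$ is transitive on $\Delta/\pm1$.

A node of \emph{any} member of $|-K_Y|$ determines a vanishing cycle in the nearby smooth members, and this lies in $\Delta$ whatever the other singularities of that member may be. Indeed, the pairs consisting of a member and a node on it form a Zariski open subset of a projective bundle over $Y$. This set is connected, and the $\Gamma$-orbit of the vanishing cycle, up to sign, is locally constant on it.

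\subsection{Two degenerations}
In this section $z,w$ denote affine coordinates on the two factors $\bP^1$ of $Y$.

\begin{lem}\label{lem:cusp}
There are $\delta,\delta'\in\Delta$ with $\delta\cdot\delta'=1$, and $(H,\Delta)$ is a vanishing lattice.
\end{lem}

\begin{proof}
At a general point of $S$ the tangent plane section has a node. There are thus affine coordinates on $\bP^3$ in which $S$ is locally a graph $x_3=x_1x_2+O(|x|^3)$. Consider the section
\[
zx_1+w^2+x_3+\lambda z^2x_2
\]
of $\cO(2,2,1)$, as a function of the local coordinates $(z,w,x_1,x_2)$. Its quadratic part $x_1(z+x_2)+w^2$ has rank three, with kernel $\{x_1=w=0,\ z=-x_2\}$. For all but one value of $\lambda$, the cubic part is non-zero on this kernel, and the origin is a singularity of type $A_2$. It can be Morsified within the linear system, by adding affine functions of the four coordinates. The two resulting vanishing cycles have intersection number $\pm1$.

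The cube of the product of the transvections in $\delta$ and $\delta'$ sends $\delta$ to $-\delta$. So $\Delta$ is a single orbit.
\end{proof}

\begin{lem}\label{lem:three}
There are pairwise orthogonal $\delta_1,\delta_2,\delta_3\in\Delta$ with $\delta_1+\delta_2+\delta_3=0$.
\end{lem}

\begin{proof}
Let $g_0,g_1,g_2$ be general sections of $\cO(2,2,1)$, $\cO(1,2,1)$ and $\cO(2,1,1)$ respectively, and put
\[
X_\epsilon=\{zg_1+wg_2=\epsilon g_0\}.
\]
This is smooth for small $\epsilon>0$. The divisor $X_0$ contains the surface $S_0=\{z=w=0\}\cong S$. On $S_0$, the sections $g_1$ and $g_2$ define two general hyperplane sections, which meet transversely in three points because $S$ is a cubic. Away from these points, $X_0$ is smooth along $S_0$.

Near each of the three points we may use $z$, $w$ and $y_i=g_i/g_0$ as coordinates, and then $X_\epsilon$ has equation $zy_1+wy_2=\epsilon$. Thus $X_0$ has three nodes on $S_0$. The vanishing spheres $\{(z,w)=\bar y,\ |y|^2=\epsilon\}$ are disjoint, so their classes are orthogonal. The map $y$ from each local Milnor fibre to $\bC^2\setminus\{0\}$ has degree $\pm1$ on the vanishing sphere, and hence induces an isomorphism on $H_3$.

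Remove from $S_0$ the three balls $|y|<r$, for a fixed small $r$. What remains is a compact four-manifold in the smooth part of $X_0$, and for $\epsilon\ll r^2$ a small isotopy moves it into $X_\epsilon$. On each of its boundary spheres $y$ still has degree $\pm1$, so these are homologous to the three vanishing spheres, up to sign. The relation follows.
\end{proof}

\subsection{The proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:cusp} and \ref{lem:three} verify the hypotheses of Proposition \ref{prop:criterion}, so $\Gamma=\Sp(H)$. This group acts transitively on primitive vectors. Write a given non-zero class as $ka$, with $k\geq1$ and $a$ primitive. Some symplectomorphism of $X$ takes the primitive class $[L_k]/k$ of Proposition \ref{prop:divisible} to $a$, and the image of $L_k$ is the required torus.
\end{proof}

\section{Other Calabi--Yau manifolds}

\subsection{A null-homologous torus}
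We reglue the halves of $X$ by a symplectomorphism of $F$, as in Gompf's fibre sum \cite{Gompf}.

\begin{lem}\label{lem:twist}
There are a symplectomorphism $\phi$ of $F$ and a class $n\in N$ with $\phi_*n=n-e$.
\end{lem}

\begin{proof}
The orthogonal complement of the lattice $U\oplus U$ of \eqref{eq:UU} in $\Lambda$ is unimodular, and contains $N$ primitively. Choose $n$ so that $h,n$ is part of a basis of $N$. There is then a vector $a_0$ in this complement with $a_0\cdot h=0$ and $a_0\cdot n=1$. Put
\[
a=a_0+e'-(1+a_0^2/2)f' .
\]
Both $a$ and $a+e$ have square $-2$ and are orthogonal to $h$, so they are represented by Lagrangian spheres (Lemma \ref{lem:rotation}). The Dehn twist in the first sends $n$ to $n+a$. The twist in the second sends $n+a$ to $n+a-(a+e)=n-e$. Let $\phi$ be their composite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Form $X_\phi$ by identifying $(\theta,x)\in\partial X_-$ with $(\theta,\phi(x))\in\partial X_+$. The gluing map preserves the orientation of $\Sigma$ and the form $\omega|_\Sigma$, so the coisotropic neighbourhood theorem makes $X_\phi$ a symplectic manifold. Each half is a Lefschetz fibration over a disc with simply connected fibre, and $\Sigma$ is connected. Hence $X_\phi$ is simply connected.

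Along $\Sigma$, the bundle $TX$ is the symplectic orthogonal sum of $TF$ and the complex line spanned by $\partial_\theta$. Shrinking $u$ to $0$ in \eqref{eq:volume} deforms the complex structure and the trivialisation $\Omega$, along $\Sigma$, to ones pulled back from $F$. Since $H^1(F)=0$, these are preserved by $\mathrm{id}\times\phi$ up to homotopy. Thus $\Omega|_{X_+}$ extends to a trivialisation of the canonical bundle of $X_\phi$, and $c_1(X_\phi)=0$.

Let $L'\subset F$ be a Maslov zero torus of class $e$, and let $L=S^1\times L'\subset\partial X_+$. By Lemma \ref{lem:maslov} it has Maslov class zero. By Lemma \ref{lem:kernel}, the cycle $S^1\times n$ in $\partial X_+$ bounds in $X_+$, and the cycle $S^1\times\phi_*n$ bounds in $X_-$. Their difference is $[L]$.
\end{proof}

\subsection{Special Lagrangian tori}\label{sec:special}
\begin{proof}[Proof of Theorem \ref{thm:special}]
Now let $F$ be the K3 cover of an Enriques surface, with covering involution $\iota$. The classes pulled back from the Enriques surface form a primitive sublattice $N\cong U(2)\oplus E_8(-2)$, with complement $T\cong U\oplus U(2)\oplus E_8(-2)$. Deformations of the Enriques surface realise an open set of period planes $\Pi\subset T_\bR$; see \cite[Chapter VIII]{BHPV}. Fix a primitive ample class $h\in N$, and give $F$ the Ricci-flat metric in this class, which is $\iota$-invariant. With $E=\bC/\bZ[i]$, the free quotient
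\[
X'=(F\times E)/\langle(\iota,-1)\rangle
\]
is projective and Ricci-flat, with trivial canonical bundle and $b_1=0$.

For each $k$ take $v=n+kw$, where $w=e+cf$, from Lemma \ref{lem:lattice}. Since $w^2>0$, no positive plane in $T_\bR$ is orthogonal to $w$, so we can normalise $\Omega$ and rotate as in Lemma \ref{lem:rotation}. Choose $\Pi$ very general, for all $k$ at once. Then an integral class $x$ orthogonal to $\im\Omega$ has component $jw$ in $T_\bQ$, where $j=x\cdot f$ is an integer. The Picard lattice of the rotated surface is therefore $(N\cap h^\perp)\oplus\bZ w$.

This lattice contains a class of positive square, so the rotated surface is projective. As $c$ is even, all squares in it are divisible by four, so there are no $(-2)$-curves. The primitive isotropic class $v$ has positive degree, hence is nef, and is the class of a smooth elliptic curve \cite[Chapter 2, Proposition 3.10]{Huybrechts}. This curve is a special Lagrangian torus $L'\subset F$.

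Let $\ell=\{\im z=1/4\}\subset E$. It is disjoint from $-\ell$, so $F\times\ell$ embeds in $X'$, and $L'\times\ell$ is an embedded special Lagrangian torus. Being calibrated, it has non-zero class. The hypersurface $F\times\ell$ bounds the image of $F\times\{|\im z|\leq1/4\}$, and $n$ extends over $X'$ because $X'$ maps to the Enriques surface. As in Lemma \ref{lem:kernel} it follows that $[n\times\ell]=0$. Hence $[L'\times\ell]=k[w\times\ell]$.
\end{proof}

\subsection{Hyperk\"ahler manifolds}
Let $A=E\times E$ with its standard flat K\"ahler form, let $K$ be its Kummer surface, and put $M=K^{[m]}$. There is a birational morphism
\[
\rho\colon M\longrightarrow Z=A^m/G,\qquad G=\{\pm1\}^m\rtimes\mathfrak S_m .
\]
It is an isomorphism over the image $Z^\circ$ of the free orbits, and we regard $Z^\circ$ as a subset of $M$. It carries a flat K\"ahler form $\omega_0$. The following smoothing argument is standard, compare \cite{Varouchas}.

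\begin{lem}\label{lem:flat}
For any compact $C\subset Z^\circ$, there is a K\"ahler form on $M$ which equals $\omega_0$ near $C$.
\end{lem}

\begin{proof}
The form $\omega_0$ extends to a closed positive current on $M$ with continuous local potentials. Its class is pulled back from an ample rational class on $Z$. As $Z$ is $\bQ$-factorial, subtracting a suitable $\rho$-exceptional $\bQ$-divisor makes this class ample \cite[Lemma 2.62]{KM}. A K\"ahler form $\alpha$ in the resulting class satisfies $\alpha=\omega_0+dd^c\varphi$ on $Z^\circ$, for a smooth function $\varphi$ on $Z^\circ$.

Let $\chi$ be a cut-off function with compact support in $Z^\circ$, equal to $1$ near $C$. For small $t>0$, the current
\[
\omega_t=(1-t)\omega_0+t\alpha-t\,dd^c(\chi\varphi)
\]
is strictly positive with continuous potentials, is smooth on $Z^\circ$, and equals $\omega_0$ near $C$. Choose $\eta>0$ so that $\omega_t+2\eta\,dd^c\chi$ is still strictly positive. Richberg's approximation theorem \cite{Richberg} gives a continuous function $\psi$ with $|\psi|<\eta/2$ for which $\omega_t+dd^c\psi$ is a smooth K\"ahler form. Now add to $\omega_t$ the $dd^c$ of a regularised maximum of $\psi$ and $\eta(2\chi-1)$.
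\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hk}]
Choose $0<\mu_1<\dots<\mu_m<1/2$ and let $\ell_j=\{\im z=\mu_j\}\subset E$. The torus $C=\prod_j(E\times\ell_j)\subset A^m$ is disjoint from its translates by the non-trivial elements of $G$, so it embeds in $Z^\circ$. Give $M$ a K\"ahler form as in Lemma \ref{lem:flat}.

Let $a_j,b_j$ be a symplectic basis for the first homology of the $j$-th copy of $E$ in $C$. For a prime $k\equiv1\bmod4$, write $k^2=x^2+y^2$ with $x,y$ prime to $k$, and set
\[
p=k(a_1\wedge a_2-b_1\wedge b_2)+x(a_1\wedge b_1-a_2\wedge b_2)+y(a_1\wedge b_2+a_2\wedge b_1).
\]
This is a primitive class in $H_2(E^2)$, of zero symplectic area and of square $2(k^2-x^2-y^2)=0$. It is therefore the class of a linear Lagrangian torus $P\subset E^2$. Let $L\subset C$ be the product of $P$, of straight circles in the classes $a_j$ for $j\geq3$, and of all the circles $\ell_j$. This is a linear Lagrangian torus.

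By Hartogs' theorem, the holomorphic volume form of $M$ pulls back to a constant form on $A^m$. So $L$ has constant phase. It follows that its Maslov class vanishes and its homology class does not.

Up to sign, the class of $L$ in $A^m$ is $p\wedge R$, where $R=\ell_1\wedge\ell_2\wedge\bigwedge_{j\geq3}(a_j\wedge\ell_j)$. The action of $-1$ on the first copy of $A$ negates the term with coefficient $x$, and the transposition of the first two copies negates the term with coefficient $y$. These two terms therefore vanish in $H_{2m}(Z;\bQ)$. They also vanish in $H_{2m}(M;\bQ)$: since $Z$ is a rational homology manifold, the Poincar\'e dual in $M$ of a cycle in $Z^\circ$ is the pull-back of its Poincar\'e dual in $Z$.

Thus $[L]$ is the sum of a multiple of $k$ and a torsion class. It is divisible by $k$ whenever $k$ does not divide the order of the torsion subgroup of $H_{2m}(M)$.
\end{proof}

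\appendix
\section{The zero class}

Lemmas \ref{lem:kernel} and \ref{lem:dual} show that the kernel of $\sigma$ is exactly $N$. The class of a Maslov zero torus in $F$ is isotropic, orthogonal to $h$, and non-zero by \cite{EV}. It cannot lie in $N$, because $N\cap h^\perp$ is negative definite. No torus $S^1\times L'$ in the neck of $X$, with $L'$ of Maslov class zero, is therefore null-homologous. Theorem \ref{thm:main} uses the fact that a definite lattice of large rank is nonetheless isotropic modulo every integer. Theorem \ref{thm:zero} instead enlarges the kernel to contain $N+\phi_*N$, to which the Hodge index theorem does not apply.

This argument concerns one particular family of tori, and proves nothing about the others. Whether a simply connected projective Calabi--Yau threefold can contain a null-homologous Maslov zero torus remains open. For $X$, by Theorem \ref{thm:main}, the zero class is the only one left undecided.

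\begin{thebibliography}{99}
\bibitem{AS} M.~Abouzaid and I.~Smith, \emph{Homological mirror symmetry for the 4-torus}, Duke Math. J. 152 (2010).
\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{Beauville} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.
\bibitem{DY} M.~Doi and N.~Yotsutani, \emph{Doubling construction of Calabi--Yau threefolds}, New York J. Math. 20 (2014).
\bibitem{EV} M.~Entov and M.~Verbitsky, \emph{Rigidity of Lagrangian embeddings into symplectic tori and K3 surfaces}, Int. Math. Res. Not. (2023).
\bibitem{Gompf} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem{HL} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
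\bibitem{Huybrechts} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.
\bibitem{Janssen} W.~A.~M.~Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983).
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{Lamotke} K.~Lamotke, \emph{The topology of complex projective varieties after S.~Lefschetz}, Topology 20 (1981).
\bibitem{Nikulin} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem{Richberg} R.~Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968).
\bibitem{SS} N.~Sheridan and I.~Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. 33 (2020).
\bibitem{ST} I.~Smith and R.~Thomas, \emph{Symplectic surgeries from singularities}, Turkish J. Math. 27 (2003).
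\bibitem{SYZ} A.~Strominger, S.-T.~Yau and E.~Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B 479 (1996).
\bibitem{Tyurin} A.~Tyurin, \emph{Fano versus Calabi--Yau}, in The Fano Conference, Univ. Torino, 2004.
\bibitem{Varouchas} J.~Varouchas, \emph{Stabilit\'e de la classe des vari\'et\'es k\"ahl\'eriennes par certains morphismes propres}, Invent. Math. 77 (1984).
\bibitem{Viterbo} C.~Viterbo, \emph{A new obstruction to embedding Lagrangian tori}, Invent. Math. 100 (1990).
\bibitem{Voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.
\end{thebibliography}

\end{document}
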